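\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GH}{\mathrm{GH}}
\newcommand{\PlGH}{\textup{Pl-GH}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hadamard matrices and planar graph homomorphisms]
{Hadamard matrices whose partition functions are easy on the plane and hard on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{05B20, 05C10, 68Q17}
\keywords{graph homomorphism, partition function, Hadamard matrix, holographic algorithm}

\begin{abstract}
Every symmetric matrix defines a partition function on graphs.
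For some matrices this function is \#P-hard in general, but is computable
in polynomial time on planar graphs. J.-Y.~Cai and A.~Maran asked whether
this is always explained by a holographic reduction to the
Fisher--Kasteleyn--Temperley algorithm.

We answer this question in the negative, using block matrices which come
from the theory of spin models. We construct symmetric Hadamard matrices
whose partition functions are computable in polynomial time on graphs with
at most one crossing, and are \#P-hard on toroidal graphs and on graphs with
two crossings. We also give a complex Hadamard matrix of order $16$ which is
tractable on planar graphs, and which does not agree on planar graphs with
any direct sum, any tensor product, or any matrix tractable on all graphs.
\end{abstract}

\maketitle

\section{Introduction}

The complexity of counting homomorphisms to a fixed graph was determined by
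M.~Dyer and C.~Greenhill \cite{DG}. Their theorem was extended to
nonnegative weights in \cite{BG}, to real weights in \cite{GGJT}, and to
complex weights in \cite{CCL}. This paper is concerned with the
corresponding problem for planar input graphs.

Graphs may have loops and multiple edges, and reductions are polynomial-time
Turing reductions. Let $M$ be a symmetric matrix whose rows and columns are
indexed by a finite set $X$. The {\em partition function\/} of $M$ on a graph
$G$ is
\[
Z_M(G)=\sum_{\tau:V(G)\to X}\ \prod_{uv\in E(G)}M(\tau(u),\tau(v)).
\]
If the entries of $M$ are algebraic numbers, we write $\GH(M)$ for the
problem of computing $Z_M(G)$ from $G$, and $\PlGH(M)$ for its restriction
to planar graphs. We call a problem {\em tractable\/} if it can be solved in
polynomial time.

It can happen that $\GH(M)$ is \#P-hard while $\PlGH(M)$ is tractable. The
basic example is the Ising model, which is solved on planar graphs by the
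Fisher--Kasteleyn--Temperley (FKT) algorithm for counting perfect matchings.
The holographic reductions of L.~G.~Valiant \cite{Va} give further examples,
and so do direct sums and tensor products. J.-Y.~Cai and A.~Maran
\cite[Section 1]{CM24} asked whether this method is {\em universal}, that
is, whether it accounts for every such matrix; see also \cite{CMY,CT}.
The answer is affirmative for matrices of order $2$, and indeed for all
Boolean counting constraint satisfaction problems \cite{CF}. It is also
affirmative for real matrices of order $3$ \cite{CM23}, and for nonnegative
nonsingular matrices of order $4$ \cite{CM24}. Matrices of arbitrary order
are studied in \cite{CMY,MCT,CT}, and C.~Liu and B.~Meng \cite{LM} recently
obtained a dichotomy for all nonnegative matrices. Planar algorithms other
than FKT are known for Holant problems, in which the variables are placed on
the edges \cite{CFGW,CFS,FCST}. To our knowledge, no matrix $M$ was known
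for which $\PlGH(M)$ requires such an algorithm.

Our examples come from the theory of spin models for link invariants.
T.~Ikuta and A.~Munemasa \cite{IM}, building on the work of T.~Ikuta and
K.~Nomura \cite{IN}, constructed spin models with blocks
$S_{ij}\otimes T_{ij}$, where
$S_{ij}(\ell,\ell')=\eta^{(\ell-\ell')(i-j)}$ for a root of unity $\eta$.
In the star-triangle relation, the sum over $\ell$ eliminates all blocks but
one \cite[Lemma 2.2]{IM}, and this leaves room to twist the blocks by scalar
factors. We apply the same summation at every vertex of a graph, with the
cyclic group replaced by an elementary abelian $2$-group.

Let $U=\FF_2^k$, $m=2^k$, and $X=U\times U$. For a symmetric matrix $T$
indexed by $U$, define the symmetric matrix $W_T$ indexed by $X$ by
\begin{equation}\label{eq:WT}
W_T((i,\ell),(j,\ell'))=(-1)^{(\ell+\ell')\cdot(i+j)}\,T(i,j),
\end{equation}
where the dot denotes the standard inner product. We prove the following.

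\begin{theorem}\label{thm:1}
Let $k\geq6$ be even, and let $B$ be a nondegenerate alternating bilinear
form on $U$. Let $W=W_T$, where
\begin{equation}\label{eq:T}
T(i,j)=
\begin{cases}
1&\text{if $i=j$,}\\
-(-1)^{B(i,j)}&\text{if $i\neq j$.}
\end{cases}
\end{equation}
Then $W$ is a symmetric Hadamard matrix of order $4^k$ with the following
properties.
\begin{itemize}
\item[{\rm(i)}] $Z_W$ can be computed in polynomial time on graphs of
crossing number at most $1$. In particular, $\PlGH(W)$ is tractable.
\item[{\rm(ii)}] Computing $Z_W$ is \textup{\#P}-hard on toroidal graphs, and
on graphs of crossing number at most $2$. Both statements hold even for
simple graphs of maximum degree at most $3$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:FKT}
Theorem~\ref{thm:1} answers the universality question in the negative. A
holographic reduction to FKT replaces the vertices and the edges of $G$ by
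plane weighted graphs, called matchgates, so that $Z_M(G)$ becomes the
weighted number of perfect matchings of the resulting graph. This identity
comes from a change of basis, and does not use the planarity of $G$. If $G$
is toroidal, then so is the resulting graph, and its perfect matchings are
counted by four Pfaffians \cite{GL,Te}. Now consider the class of matrices
$M$ for which $Z_M$ is tractable on toroidal graphs of maximum degree at
most $3$. It contains all matrices admitting a holographic reduction to FKT,
and all matrices for which $\GH(M)$ is tractable. It is closed under direct
sums and tensor products. By Theorem~\ref{thm:1}~(ii), it does not contain
$W$, unless every problem in \#P is tractable.
\end{remark}

The proof of Theorem~\ref{thm:1}~(i) shows that $Z_W=Z_{W_{T_0}}$ on planar
graphs, where $T_0(i,j)=(-1)^{B(i,j)}$, and that $\GH(W_{T_0})$ is tractable.
Equality of partition functions on planar graphs corresponds to quantum
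isomorphism \cite{MR,CY}, and one might hope that universality holds up to
this equivalence. With complex weights, however, the list of tractable
matrices has to be enlarged even then.

\begin{theorem}\label{thm:2}
Let $k=2$, and let $\xi$ be a primitive $16$-th root of unity. Let $W'=W_T$,
where $T(i,j)=h(i+j)$ and
\[
h(00)=1,\qquad h(01)=h(10)=\xi,\qquad h(11)=\xi^4.
\]
\begin{itemize}
\item[{\rm(i)}] $\PlGH(W')$ is tractable.
\item[{\rm(ii)}] Let $M$ be any complex symmetric matrix such that
$Z_M=Z_{W'}$ on planar graphs. Then $\GH(M)$ is \textup{\#P}-hard, and no
ordering of the indices makes $M$ a direct sum or a tensor product of two
smaller square matrices.
\end{itemize}
\end{theorem}

Besides \cite{IM}, our algorithms use two known ideas. One is the
description of the bicycles of a plane graph by its medial curves, due to
H.~Shank \cite{Sh} (see \cite[Chapter 17]{GR}). The other is to take closed
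curves as new variables, and to use the fact that two closed curves in the
plane cross an even number of times. This was done for the six-vertex model
by J.-Y.~Cai, Z.~Fu and S.~Shao \cite{CFS}. The block form (\ref{eq:WT})
makes such curves appear in the partition function of a single symmetric
matrix. We also note that the change of sign on the diagonal blocks in
(\ref{eq:T}) is of the kind used in \cite{BIK} to construct strongly regular
graphs.

\section{Partition functions of block matrices}\label{sec:2}

A {\em complex Hadamard matrix\/} of order $n$ is a matrix $M$ with entries
of absolute value $1$ such that $MM^*=nI$. The first lemma is the analogue
for $U$ of \cite[Proposition 5.1]{IN}.

\begin{lemma}\label{lem:had}
If all entries of $T$ have absolute value $1$, then $W_T$ is a complex
Hadamard matrix.
\end{lemma}
\begin{proof}
Consider the inner product of the rows $(i_1,\ell_1)$ and $(i_2,\ell_2)$,
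which is a sum over $(j,\ell)\in X$. The sum over $\ell$ vanishes unless
$i_1=i_2$. If $i_1=i_2$, the inner product is
$m\sum_j(-1)^{(\ell_1+\ell_2)\cdot(i_1+j)}=m^2\delta_{\ell_1,\ell_2}$.
\end{proof}

Let $G$ be a graph and $\phi:V(G)\to U$. For an edge $e=uv$ and a vertex $v$,
put
\[
\delta\phi(e)=\phi(u)+\phi(v),\qquad
\Delta\phi(v)=\sum_{e\ni v}\delta\phi(e).
\]
Loops contribute $0$. We call $\phi$ {\em harmonic\/} if $\Delta\phi=0$. At a
vertex with label $i_0$ having three neighbors with labels $i_1,i_2,i_3$,
this is the condition $i_0=i_1+i_2-i_3$ of \cite[Lemma 2.2]{IM}.

\begin{lemma}\label{lem:sum}
For every graph $G$, we have
\[
Z_{W_T}(G)=m^{|V(G)|}\sum_{\phi\ \mathrm{harmonic}}\
\prod_{uv\in E(G)}T(\phi(u),\phi(v)).
\]
\end{lemma}
\begin{proof}
Write $\tau(v)=(\phi(v),\ell_v)$. Then
\[
\sum_{uv\in E(G)}(\ell_u+\ell_v)\cdot(\phi(u)+\phi(v))
=\sum_{v\in V(G)}\ell_v\cdot\Delta\phi(v).
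\]
The sum over $\ell_v$ gives the factor $m$ if $\Delta\phi(v)=0$, and $0$
otherwise.
\end{proof}

Next we describe harmonic functions by means of curves. Let $\Sigma$ be a
sphere, a closed disc, or a closed annulus. Consider a finite family of
curves on $\Sigma$, each of which is a closed curve in the interior or an arc
with both endpoints on $\partial\Sigma$. We assume that all intersections
and self-intersections are transversal double points in the interior, finite
in number, and we call them {\em crossings}. The components of the complement
of the curves are called {\em regions}. A region is {\em inner\/} if it does
not meet $\partial\Sigma$. A {\em diagram\/} $\DD$ is such a family together
with a checkerboard shading of its regions.

The graph $\Gamma=\Gamma(\DD)$ has the shaded regions as its vertices, and
each crossing is an edge joining the two shaded regions which meet there.
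The unshaded regions form a graph $\Gamma^*$ in the same way. We write
$\omega$ for the number of connected components of $\Gamma^*$. Every plane
graph is $\Gamma(\DD)$ for a diagram on the sphere, its {\em medial
diagram\/}: thicken the vertices to discs and the edges to bands, and pinch
each band to a point at its middle.

A {\em labeling\/} of $\DD$ assigns an element of $U$ to every region, so
that the four labels around each crossing have sum $0$. Equivalently, the sum
of the labels on the two sides of a curve is constant along that curve. We
call this constant the {\em color\/} of the curve. If $\phi$ is the
restriction of a labeling to $V(\Gamma)$, and $e$ is a crossing of curves
with colors $c$ and $c'$, then
\begin{equation}\label{eq:color}
\delta\phi(e)=c+c'.
\end{equation}
In particular, $\delta\phi$ vanishes at self-crossings.

\begin{lemma}\label{lem:label}
Let $\DD$ be a diagram on $\Sigma$. If $\Sigma$ is an annulus, assume that
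some curve $\gamma$ of $\DD$ is a simple closed curve separating the two
boundary circles.
\begin{itemize}
\item[{\rm(i)}] Let $\phi$ be the restriction of a labeling to $V(\Gamma)$,
and let $v\in V(\Gamma)$. Then $\Delta\phi(v)$ is the sum, over the endpoints
of arcs lying on the border of $v$, of the label of the unshaded region at
that endpoint. In particular, $\Delta\phi(v)=0$ if $v$ is inner.
\item[{\rm(ii)}] If $\phi:V(\Gamma)\to U$ satisfies $\Delta\phi(v)=0$ for all
inner $v$, then $\phi$ extends to exactly $m^{\omega}$ labelings.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The crossings cut the curves into segments. For each end of each segment
bordering $v$, take the label of the unshaded region on the other side of
the segment. These labels have sum $0$, since a segment has two ends or none.
The two ends forming a corner of $v$ at a crossing $e$ contribute
$\delta\phi(e)$, and the remaining ends are endpoints of arcs.

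(ii) We have to label $V(\Gamma^*)$ so that the labels at the ends of each
edge $e$ have sum $\delta\phi(e)$. There are exactly $m^\omega$ ways to do
so, provided that $\delta\phi$ has sum $0$ on every cycle $C$ of $\Gamma^*$.
Draw $C$ as a simple closed curve in the interior of $\Sigma$, passing only
through unshaded regions and crossings. Let $S$ be the set of shaded regions
on one side of it. The edges of $\Gamma$ with exactly one end in $S$ are the
crossings on $C$. Hence
\begin{equation}\label{eq:flux}
\sum_{e\in C}\delta\phi(e)=\sum_{v\in S}\Delta\phi(v).
\end{equation}
If one side of $C$ contains no boundary circle, then (\ref{eq:flux}) is $0$.
Otherwise $\Sigma$ is an annulus, and (\ref{eq:flux}) equals the sum $\Phi$ of
$\Delta\phi$ over the shaded regions meeting the first boundary circle. The
same argument, with $\gamma$ in place of $C$, shows that $\Phi$ is the sum of
$\delta\phi$ over the crossings on $\gamma$. Taken in their order along
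$\gamma$, these crossings form a closed walk in $\Gamma$. Therefore $\Phi=0$.
\end{proof}

Suppose that $\Sigma$ is a sphere or a disc, and that $\gamma$ is a closed
curve of $\DD$. The winding number modulo $2$ gives a function $w_\gamma$
from the regions to $\FF_2$ which changes its value exactly when we cross
$\gamma$. It is constant along $\partial\Sigma$. Consequently,
\begin{equation}\label{eq:even}
\text{$\gamma$ crosses every other curve of $\DD$ an even number of times.}
\end{equation}

We need two known results on complexity.

\begin{lemma}[{\cite{CCLL}}]\label{lem:gauss}
Fix a positive integer $\nu$. Given a polynomial
$f\in\ZZ[x_1,\dots,x_t]$ of degree at most $2$, the sum
$\sum_{x\in\ZZ_\nu^t}\exp(2\pi\sqrt{-1}f(x)/\nu)$ can be computed in
polynomial time.
\end{lemma}

\begin{lemma}[{\cite{BG}}]\label{lem:BG}
Let $P$ be a symmetric matrix whose entries are nonnegative real algebraic
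numbers. If $P$ is positive definite and is not diagonal, then $\GH(P)$ is
\textup{\#P}-hard.
\end{lemma}

Lemma~\ref{lem:BG} is a special case of the theorem of A.~Bulatov and
M.~Grohe, which gives hardness whenever $P$ has a non-bipartite connected
component of rank at least $2$.

\section{Proof of Theorem~\ref{thm:1}}

In this section, $T$ is the matrix (\ref{eq:T}). Define $g:U\to\FF_2$ by
$g(0)=0$ and $g(u)=1$ for $u\neq0$, so that
\[
T(i,j)=(-1)^{B(i,j)+g(i+j)}.
\]
By Lemma~\ref{lem:had}, $W$ is a symmetric Hadamard matrix, and hence
$W^2=m^2I$.

We first prove (i). Let $G$ have crossing number at most $1$. We claim that
we can find, in polynomial time, a set $E_0$ of at most $8$ edges such that
\begin{equation}\label{eq:E0}
\sum_{e\in E(G)}g(\delta\phi(e))=\sum_{e\in E_0}g(\delta\phi(e))
\quad\text{for every harmonic $\phi$.}
\end{equation}
If $G$ is planar, apply Lemma~\ref{lem:label}~(ii) to its medial diagram.
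Then (\ref{eq:color}) and (\ref{eq:even}) give (\ref{eq:E0}) with
$E_0=\emptyset$.

Suppose that $G$ is not planar. By one planarity test for each pair of edges,
we find a drawing on the sphere whose only crossing point lies on two edges
$e_1,e_2$. Take the medial diagram of $G-\{e_1,e_2\}$, and remove a small open
disc around that point. Prolong the shaded regions of the ends of $e_1,e_2$
along the four half-edges until they reach the boundary. We obtain a diagram
on a disc with four arcs, whose graph is $G-\{e_1,e_2\}$, and whose inner
vertices are not incident with $e_1$ or $e_2$. Thus
Lemma~\ref{lem:label}~(ii) applies to every harmonic function on $G$. Let
$E_0$ consist of $e_1$, $e_2$, and one crossing for each pair of distinct
arcs which cross an odd number of times. Then $|E_0|\leq 2+\binom42$, and
(\ref{eq:E0}) follows from (\ref{eq:color}) and (\ref{eq:even}).

By Lemma~\ref{lem:sum} and (\ref{eq:E0}),
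\[
Z_W(G)=m^{|V(G)|}\sum_{a\in U^{E_0}}(-1)^{\sum_{e\in E_0}g(a_e)}
\sum_{\phi}(-1)^{\sum_{uv\in E(G)}B(\phi(u),\phi(v))},
\]
where $\phi$ runs over the harmonic functions with $\delta\phi(e)=a_e$ for all
$e\in E_0$. These are the solutions of a system of linear equations over
$\FF_2$, and the last exponent is a quadratic polynomial. So each of the at
most $m^8$ inner sums is computed by Gaussian elimination and
Lemma~\ref{lem:gauss}. This proves (i).

For the proof of (ii), we need the following identity, which is the
counterpart of \cite[Lemma 3.1]{IM}.

\begin{lemma}\label{lem:six}
Let $\rho,a,b\in U$, and put
$(i_0,i_1,i_2,i_3)=(\rho,\rho+a,\rho+b,\rho+a+b)$. Then
\[
\prod_{0\leq s<t\leq3}T(i_s,i_t)=(-1)^{B(a,b)}.
\]
\end{lemma}
\begin{proof}
The six sums $i_s+i_t$ are $a$, $b$, $a+b$, each taken twice, so the terms
involving $g$ cancel. The form $B$ is symmetric and alternating. Hence the
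terms of $\sum_{s<t}B(i_s,i_t)$ involving $\rho$ have sum
$3B(\rho,a+b+(a+b))=0$, and the others have sum
$B(a,b)+B(a,a+b)+B(b,a+b)=B(a,b)$.
\end{proof}

Let $p\in\{4,8\}$, and put $q=m/p\geq8$. Let $P$ be the matrix of order $q$
with diagonal entries $q^2$ and off-diagonal entries $(q-4)^2$. By
Lemma~\ref{lem:BG}, $\GH(P)$ is \#P-hard. We shall reduce it to the
computation of $Z_W$ on toroidal graphs if $p=4$, and on graphs of crossing
number at most $2$ if $p=8$.

Let $K_0$ be an input of $\GH(P)$. We may assume that $K_0$ is connected,
has no loops, and has at least one edge. Let $K$ be obtained by replacing
each edge of $K_0$ by two paths of length $2$. Then $K$ is connected and
bipartite, all its degrees are even, and $|E(K)|$ is even. Let $J$ be the
all-ones matrix of order $q$. Since $(J-2I)^2=(q-4)J+4I$, we have
\begin{equation}\label{eq:potts}
Z_{J-2I}(K)=Z_P(K_0).
\end{equation}
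Choose cycles $C_1,\dots,C_s$ forming a basis of the cycle space of $K$ over
$\FF_2$. They have even length.

We construct a diagram $\DD$ on an annulus, which we regard as a rectangle
whose left and right sides are identified. There are $N=|E(K)|+2s+2$ strands
running from left to right. They are named $\mathsf{x}_e$ $(e\in E(K))$ and
$\mathsf{y}_t,\mathsf{y}'_t$ $(0\leq t\leq s)$, and on the left side
$\mathsf{y}_t$ and $\mathsf{y}'_t$ are at adjacent heights. The strands pass
through the following three parts, in this order.
\begin{itemize}
\item[(a)] The strands are horizontal, and are crossed by $p$ vertical arcs
joining the bottom to the top, numbered $1,\dots,p$ from left to right.
\item[(b)] For each pair $(t,e)$ with $1\leq t\leq s$ and $e\in C_t$, there is
one piece of the following form. First, at most $2N$ crossings of adjacent
strands bring $\mathsf{y}_0,\mathsf{y}_t,\mathsf{x}_e$ to three consecutive
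heights. Then these three strands make six crossings, alternately between
the lower two and the upper two; this restores their order. Finally, the
first sequence of crossings is undone by its mirror image.
\item[(c)] For $0\leq t\leq s$, the strands $\mathsf{y}_t$ and
$\mathsf{y}'_t$ cross once.
\end{itemize}
Each $\mathsf{x}_e$ becomes a simple closed curve separating the bottom from
the top, so the hypothesis of Lemma~\ref{lem:label} is satisfied. The strands
$\mathsf{y}_t$ and $\mathsf{y}'_t$ together form one closed curve.

We call the part of the annulus between the arcs $j$ and $j+1$ the
{\em column\/} $j$, where indices are read modulo $p$. The parts (b) and (c)
lie in column $p$. A point has {\em level\/} $a$ if there are $a$ strands
below it. We shade the points of column $j$ and level $a$ for which $j+a$ is
odd. Let $R_j$ and $R'_j$ be the bottom and the top region of column $j$.
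These $2p$ regions are the only ones which are not inner. Since $N$ is even,
$R_j$ and $R'_j$ are shaded if and only if $j$ is odd.

We obtain a graph $G_p$ from $\Gamma=\Gamma(\DD)$ by joining each of the
following pairs of vertices by a new path of length $2$:
\begin{equation}\label{eq:pairs}
\begin{array}{ll}
\{R_1,R'_1\},\ \{R_3,R'_3\}&\text{if $p=4$,}\\[2pt]
\{R_1,R_5\},\ \{R_3,R_7\},\ \{R'_1,R'_5\},\ \{R'_3,R'_7\}&\text{if $p=8$.}
\end{array}
\end{equation}
The graph $G_p$ is constructed from $K_0$ in polynomial time. The graph $G_4$
is toroidal, since the two new paths can be drawn disjointly in a second
annulus joining the top to the bottom. The graph $G_8$ has crossing number at
most $2$, since we can cap each boundary circle with a disc in which two of
the new paths cross once.

A labeling of $\DD$ is determined by the labels $r_j$ of $R_j$, the colors
$x_e$ of $\mathsf{x}_e$, and the common colors $y_t$ of $\mathsf{y}_t$ and
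$\mathsf{y}'_t$. Indeed, the label at a point of column $j$ is $r_j$ plus the
sum of the colors of the strands below that point. Conversely, this rule
defines a labeling for every choice of $r_j,x_e,y_t\in U$. The arc $j$ has
color
\[
d_j=r_{j-1}+r_j,
\]
and $R'_j$ has label $r_j+\sum_ex_e$. For $r=(r_1,\dots,r_p)$ and $c\in U$,
put
\[
\psi_r(c)=(-1)^{|\{j\mid d_j=c\}|}.
\]

\begin{lemma}\label{lem:weight}
Let $\phi$ be the restriction to $V(\Gamma)$ of the labeling given by
$(r,x,y)$. Then
\[
\prod_{uv\in E(\Gamma)}T(\phi(u),\phi(v))
=\prod_{e\in E(K)}\psi_r(x_e)\,
\prod_{t=1}^s(-1)^{B(y_t+y_0,\ \sum_{e\in C_t}x_e)}.
\]
\end{lemma}
\begin{proof}
We compute the contributions of the three parts separately.

(a) Let $\sigma_a$ be the sum of the colors of the lowest $a$ strands in this
part. The $p$ crossings on the strand between the levels $a$ and $a+1$ join
the label $r_j+\sigma_a$ to the labels $r_{j-1}+\sigma_{a+1}$ and
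$r_{j+1}+\sigma_{a+1}$, where $j+a$ is odd. The sum of the values of $B$ on
these edges is
\[
\sum_{j+a\ \mathrm{odd}}B(r_j+\sigma_a,\ r_{j-1}+r_{j+1})
=\sum_{j=1}^pB(r_j,r_{j+1}),
\]
because $\sum_{j+a\ \mathrm{odd}}(r_{j-1}+r_{j+1})=0$. This is independent of
$a$, and $N$ is even, so the terms involving $B$ cancel. By (\ref{eq:color}),
the terms involving $g$ on a strand of color $c$ give
$\prod_j(-1)^{g(c+d_j)}$, which equals $\psi_r(c)$ since $p$ is even. The
factors for $\mathsf{y}_t$ and $\mathsf{y}'_t$ cancel. Thus (a) contributes
$\prod_e\psi_r(x_e)$.

(b) Consider the piece for $(t,e)$. A crossing of the first sequence and its
mirror image join the same two labels, so their weights have product $1$. It
remains to consider the six middle crossings. Put
$(c_1,c_2,c_3)=(y_t,x_e,y_0)$. Exactly one of the regions immediately below
and immediately above the three strands is shaded. By symmetry, assume that
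it is the lower one, and let $\rho$ be its label. The other shaded regions
involved lie between the upper two strands. Each of the three strands comes
to the top in turn, so their labels are
\[
\rho+c_1+c_2,\qquad\rho+c_1+c_3,\qquad\rho+c_2+c_3.
\]
The three lower crossings join $\rho$ to each of these labels, and the three
upper crossings join these labels in pairs. By Lemma~\ref{lem:six}, the piece
contributes $(-1)^{B(y_t+y_0,\,x_e+y_0)}$. Since $|C_t|$ is even, the product
over $e\in C_t$ is the factor in the statement.

(c) By (\ref{eq:color}), each of these crossings joins two equal labels, and
has weight $1$.
\end{proof}

Let $\mathcal{R}_4=U^4$, and let
\[
\mathcal{R}_8=\{r\in U^8\mid r_1=r_5,\ r_3=r_7,\ r_2+r_4+r_6+r_8=0\}.
\]

\begin{lemma}\label{lem:Gp}
We have
\[
Z_W(G_p)=m^{|V(G_p)|-\omega+s}\sum_{r\in\mathcal{R}_p}\
\sum_{\kappa:V(K)\to U}\ \prod_{uv\in E(K)}\psi_r(\kappa(u)+\kappa(v)).
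\]
\end{lemma}
\begin{proof}
In this proof, $\Delta$ refers to the graph $\Gamma$. Let $\{v,v'\}$ be a pair
in (\ref{eq:pairs}), and let $w$ be the middle vertex of the new path. A
function $\phi$ on $V(G_p)$ is harmonic at $w$, $v$ and $v'$ if and only if
\begin{equation}\label{eq:match}
\phi(v)=\phi(v'),\qquad\Delta\phi(v)=\Delta\phi(v'),
\end{equation}
and $\phi(w)=\phi(v)+\Delta\phi(v)$. In this case the weights of the two new
edges have product $1$. Thus the harmonic functions on $G_p$ correspond
bijectively, with the same weights, to the functions on $V(\Gamma)$ which
satisfy (\ref{eq:match}) for all pairs and $\Delta\phi=0$ at all inner
vertices.

By Lemma~\ref{lem:label}, these are the restrictions of the labelings which
satisfy (\ref{eq:match}), each obtained $m^\omega$ times, and
\[
\Delta\phi(R_j)=\Delta\phi(R'_j)=r_{j-1}+r_{j+1}\qquad(j\text{ odd}).
\]
Hence (\ref{eq:match}) means $\sum_ex_e=0$ if $p=4$, and $r\in\mathcal{R}_8$
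if $p=8$.

Now apply Lemmas~\ref{lem:sum} and \ref{lem:weight}, and sum over
$y_0,\dots,y_s$. Since $B$ is nondegenerate, we obtain the factor $m^{s+1}$ if
$\sum_{e\in C_t}x_e=0$ for all $t\geq1$, and $0$ otherwise. The former holds
if and only if there is $\kappa:V(K)\to U$ with $x_{uv}=\kappa(u)+\kappa(v)$
for all edges $uv$, and then there are $m$ such functions $\kappa$. For these
$x$, the condition $\sum_ex_e=0$ is automatic, because all degrees of $K$ are
even. The formula follows.
\end{proof}

We now complete the proof of (ii). For $r\in\mathcal{R}_p$, the list
$d_1,\dots,d_p$ consists of the sums $r_a+r_b$ with $a\in\{1,3\}$ and $b$
even. So it is the list of values of an affine map to $U$ from $\FF_2^2$ if
$p=4$, and from $\FF_2^3$ if $p=8$. This map has base point $r_1+r_2$ and
direction vectors $r_1+r_3$, $r_2+r_4$ and, if $p=8$, $r_2+r_6$.

If the map is not injective, it takes every value an even number of times.
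Then $\psi_r=1$, and the sum over $\kappa$ in Lemma~\ref{lem:Gp} is
$m^{|V(K)|}$. If the map is injective, its image is a coset $d+L$ of a
subspace $L$ with $p$ elements, and $\psi_r$ is $-1$ on this coset and $1$
elsewhere. Add $d$ to $\kappa$ on one side of the bipartition of $K$. An edge
then has weight $-1$ if its ends have the same image in $U/L$, and $1$
otherwise. So the sum over $\kappa$ is $p^{|V(K)|}Z_{J-2I}(K)$. By
(\ref{eq:potts}), we obtain
\[
Z_W(G_p)=m^{|V(G_p)|-\omega+s}
\left(\alpha\,m^{|V(K)|}+\beta\,p^{|V(K)|}Z_P(K_0)\right),
\]
where $\alpha$ and $\beta$ are the numbers of $r\in\mathcal{R}_p$ of the first
and the second kind. They depend only on $k$ and $p$, and $\beta>0$. Hence
$Z_P(K_0)$ can be computed from $Z_W(G_p)$ in polynomial time.

Finally, since $W^2=m^2I$, each of the following operations multiplies $Z_W$
by $m^2$: splitting a vertex into two vertices joined by a path of length
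$2$, and replacing an edge by a path of length $3$. Performing them within
the given drawing, we turn $G_p$ into a simple graph of maximum degree at
most $3$, without creating crossings. Theorem~\ref{thm:1} is proved.

\section{Block matrices invariant under translations}

In this section $k$ is arbitrary. Let $h$ be a function on $U$ whose values
are roots of unity, with $h(0)=1$. Put
\[
T(i,j)=h(i+j),\qquad A(i,j)=h(i+j)^2.
\]
Together with the dichotomy of \cite{CCL}, the next proposition determines
the complexity of $\PlGH(W_T)$ for every such $h$.

\begin{proposition}\label{prop:equiv}
The problems $\PlGH(W_T)$ and $\GH(A)$ are reducible to each other.
\end{proposition}
\begin{proof}
Let $\DD$ be a diagram on the sphere. By (\ref{eq:even}), we may define a
loopless graph $K(\DD)$ whose vertices are the curves of $\DD$, two distinct
curves being joined by half as many edges as they have crossings. Every
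assignment of colors $c_\gamma\in U$ to the curves comes from exactly $m$
labelings, namely $\rho+\sum_\gamma w_\gamma c_\gamma$ with $\rho\in U$. Hence
Lemmas~\ref{lem:sum}, \ref{lem:label} and (\ref{eq:color}) give
\begin{equation}\label{eq:transfer}
Z_{W_T}(\Gamma(\DD))=m^{|V(\Gamma(\DD))|+1-\omega}\,Z_A(K(\DD)).
\end{equation}
Applied to medial diagrams, this reduces $\PlGH(W_T)$ to $\GH(A)$.

Conversely, let $K$ be an input of $\GH(A)$. Since $A(i,i)=1$, we may assume
that $K$ has no loops. Choose $\nu\geq1$ such that all entries of $A$ are
$\nu$-th roots of unity. Draw one circle for each vertex of $K$, in general
position, so that any two of them cross twice. If two vertices are joined by
$t\geq0$ edges, replace one crossing of their circles by a chain of
$2(t+\nu)-1$ crossings. For the resulting diagram $\DD$, the two vertices are
joined by $t+\nu$ edges in $K(\DD)$. Thus $Z_A(K(\DD))=Z_A(K)$, and
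(\ref{eq:transfer}) gives the other reduction.
\end{proof}

We now prove Theorem~\ref{thm:2}~(i). Identify $00,01,11,10\in\FF_2^2$ with
$0,1,2,3\in\ZZ_4$, respectively. Then $A(i,j)=\zeta^{(i-j)^2}$, where
$\zeta=\xi^2$ is a primitive $8$-th root of unity. Note that $x^2$ modulo $8$
depends only on $x$ modulo $4$. Therefore
\[
Z_A(K)=2^{-|V(K)|}\sum_{x\in\ZZ_8^{V(K)}}\zeta^{\sum_{uv\in E(K)}(x_u-x_v)^2}.
\]
By Lemma~\ref{lem:gauss}, $\GH(A)$ is tractable, and so is $\PlGH(W')$ by
Proposition~\ref{prop:equiv}.

\section{Indecomposability and hardness}

In this section we prove Theorem~\ref{thm:2}~(ii). As in
\cite[Section 5]{IM}, the obstruction is found in the set of entries. For a
matrix $M$, let $\Sq(M)$ be the set of the squares of its entries. From now
on, $M$ is a complex symmetric matrix with $Z_M=Z_{W'}$ on planar graphs.

\begin{lemma}\label{lem:entries}
The matrix $M$ is a complex Hadamard matrix of order $16$ whose diagonal
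entries are $1$. It has the same multiset of entries as $W'$. In particular,
\begin{equation}\label{eq:sq}
\Sq(M)=\{1,-1,\xi^2\},
\end{equation}
and exactly one quarter of the entries of $M$ are $\pm1$.
\end{lemma}
\begin{proof}
The graph with one vertex shows that $M$ has order $16$. One vertex with $t$
loops gives the $t$-th power sum of the diagonal entries, and two vertices
joined by $t$ edges give the $t$-th power sum of all entries. These power
sums determine the two multisets, which are therefore those of $W'$.

The entries of $M$ and $W'$ are thus $16$-th roots of unity, so $15$ parallel
edges represent the complex conjugate matrix, and $\overline{M}=M^*$. The
$4$-cycle whose edges have multiplicities $1,15,1,15$ is planar. Hence
$\tr((MM^*)^2)=\tr((W'W'^*)^2)=16^3$ by Lemma~\ref{lem:had}. The Hermitian
matrix $MM^*$ has all diagonal entries $16$, so its other entries vanish.
\end{proof}

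Since $M$ has no zero entry, it is not a direct sum.

\begin{lemma}\label{lem:tensor}
No ordering of the indices makes $M$ a tensor product of two smaller square
matrices.
\end{lemma}
\begin{proof}
Suppose $M=M_1\otimes M_2$, where both factors have order at least $2$. After
rescaling, their diagonal entries are $1$. Then $M_1$ and $M_2$ are principal
submatrices of $M$, and they are symmetric complex Hadamard matrices. We have
$\Sq(M_1)\Sq(M_2)=\Sq(M)$, and both sets on the left are contained in
$\Sq(M)$. By (\ref{eq:sq}), we may assume $\xi^2\in\Sq(M_1)$. Since
$-\xi^2,\xi^4\notin\Sq(M)$, it follows that $\Sq(M_2)=\{1\}$ and
$\Sq(M_1)=\{1,-1,\xi^2\}$.

A symmetric complex Hadamard matrix of order $2$ with diagonal entries $1$
has $\Sq=\{1,-1\}$. Hence both factors have order $4$. By
Lemma~\ref{lem:entries}, only four entries of $M_1$ are $\pm1$, so its
off-diagonal entries lie in $\{\pm\xi,\pm\xi^4\}$. Choose $x,y$ with
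$M_1(x,y)=\pm\xi$. The orthogonality of the rows $x$ and $y$ expresses
$\xi+\xi^{-1}$ as a sum of two elements of $\{\pm1,\pm\xi^3,\pm\xi^{-3}\}$.
This is impossible, since $\xi^{-1}=-\xi^7$, $\xi^{-3}=-\xi^5$, and
$1,\xi,\dots,\xi^7$ are linearly independent over $\QQ$.
\end{proof}

It remains to prove hardness. The argument is a version of the group
condition of \cite{GGJT,CCL}.

\begin{lemma}\label{lem:hard}
The problem $\GH(M)$ is \textup{\#P}-hard.
\end{lemma}
\begin{proof}
Let $Y$ be the index set of $M$, and put
\begin{align*}
F(a,b,c,d)&=\sum_{x\in Y}M(a,x)\overline{M(b,x)}M(c,x)\overline{M(d,x)},\\
P(d,d')&=\sum_{a,b,c\in Y}|F(a,b,c,d)|^2\,|F(a,b,c,d')|^2.
\end{align*}
As conjugation is represented by $15$ parallel edges, $Z_P(G)$ is the value
of $Z_M$ on the graph obtained by replacing each edge of $G$ by a fixed
graph. So $\GH(P)$ reduces to $\GH(M)$. The matrix $P$ is a sum of
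nonnegative positive semidefinite matrices, one for each triple $(a,b,c)$.
Since $F(a,a,c,d)=16\delta_{c,d}$, it is positive definite. By
Lemma~\ref{lem:BG}, it suffices to show that $P$ is not diagonal.

Suppose that $P$ is diagonal. Then for each $(a,b,c)$ there is at most one $d$
with $F(a,b,c,d)\neq0$. The rows $M_d$ form an orthogonal basis, so the
entrywise product $M_a\overline{M_b}M_c$ is a scalar multiple of a row. Fix
$o\in Y$, and put
\[
\chi(x,y)=\frac{M(x,y)}{M(x,o)M(o,y)}.
\]
The rows of $\chi$ are distinct and have entry $1$ in column $o$. Taking
$b=o$, we see that they are closed under the entrywise product. Thus $Y$
becomes an abelian group of order $16$ with zero element $o$, and $\chi$ is a
nondegenerate symmetric bicharacter on $Y$. Since $\chi(x,x)=M(x,o)^{-2}$, we
have
\[
M(x,y)^2=\frac{\chi(x,y)^2}{\chi(x,x)\chi(y,y)}=\chi(x-y,x-y)^{-1}.
\]
Therefore, by (\ref{eq:sq}),
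\begin{equation}\label{eq:Q}
\{\chi(x,x)\mid x\in Y\}=\{1,-1,\xi^{-2}\}.
\end{equation}

Choose $x$ with $\chi(x,x)=\xi^{-2}$. The order of $x$ is $8$ or $16$. If it
were $16$, then $x$ would generate $Y$, and $\chi(8x,\cdot)$ would be trivial,
contrary to nondegeneracy. So $x$ has order $8$. The kernel of the character
$\chi(x,\cdot)$ is then a subgroup $\langle z\rangle$ of order $2$, and
$Y=\langle x\rangle\oplus\langle z\rangle$. Nondegeneracy gives
$\chi(z,z)=-1$. Hence $\chi(x+z,x+z)=-\xi^{-2}$, which contradicts
(\ref{eq:Q}).
\end{proof}

This proves Theorem~\ref{thm:2}. We end with some problems which are not
settled here.
\begin{enumerate}
\item Classify $\PlGH(M)$ for all real, or all complex, symmetric matrices.
\item Find the smallest order of a real symmetric matrix which is tractable on
planar graphs and \#P-hard on toroidal graphs. By Theorem~\ref{thm:1}, it is
at most $4096$.
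\item Determine the complexity of $Z_W$ on projective-planar graphs, and that
of $Z_{W'}$ on toroidal graphs.
\end{enumerate}

\end{document}
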